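\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\X{\mathcal X}\def\T{\mathbf T}\def\eps{\varepsilon}\def\de{{\rm d}}
\def\ALG{{\sf ALG}}\def\OPT{{\sf OPT}}\def\sQ{{\sf Q}}\def\sW{{\sf W}}

\title{Optimization of diluted spin glasses:\\ the overlap gap is the only obstruction to local algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a random optimization problem with $n$ variables and about $\alpha n$ independent clauses, such as MAXCUT, MAX-$K$-SAT or a diluted spin glass. Such problems are expected to be easy unless their near optima display an overlap gap. We prove a form of this principle for every problem of this type, at every fixed density. Each energy level below a threshold is reached by a local algorithm in time $O(n)$. At each level above the same threshold, a bounded grid of correlated instances has an overlap gap, with probability exponentially close to one. No assumption is made on the Gibbs measure.

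As a side result, we show that continuous replica symmetry breaking solutions of the cavity equations can be realized by message passing at fixed degree.
\end{abstract}

\section{Introduction and main result}

Fix a finite alphabet $\X$, an integer $K\ge2$, a density $\alpha>0$, and a probability distribution on a finite set of functions $J:\X^K\to[0,1]$. A random \emph{clause} $c$ consists of a function $J_c$ with this distribution and an independent uniform tuple $\partial c\in[n]^K$. An instance $G$ is a collection of ${\rm Poisson}(\alpha n)$ independent clauses. We study the problem
\begin{equation}
\text{maximize }\ H_G(\sigma)=\frac1n\sum_{c\in G}J_c(\sigma_{\partial c})\qquad\text{subject to }\ \sigma\in\X^n ,
\end{equation}
and set $\OPT=\limsup_n\E\max_\sigma H_G(\sigma)$. Examples are MAX-$q$-CUT on sparse Erd\H{o}s--R\'enyi graphs, MAX-$K$-SAT, and the diluted $K$-spin models.

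For the Sherrington--Kirkpatrick (SK) model, Montanari \cite{Mon} gave an efficient near-optimal algorithm, assuming that the overlap distribution has no gap. He also put forward a general principle: objectives without an overlap gap should be easy to optimize. The assumption has since been proved for SK \cite{Lop}. For sparse problems at fixed density, the literature mostly goes in the opposite direction, deriving hardness from a gap. Here we derive an algorithm from the absence of one.

A \emph{local algorithm} attaches i.i.d.\ seeds to variables and clauses, and computes $\sigma_v$ from the neighborhood of $v$ of some fixed radius. Its energy converges in probability to a constant. Let $\ALG$ be the supremum of these constants.

As in \cite{CGPR,BH,HS}, the gap concerns several correlated instances. Given integers $m,k$, let $(G_{j,a})_{j\le m,\,a\le k}$ be independent \emph{blocks}, each of ${\rm Poisson}(\alpha n/m)$ clauses. We call $j$ the \emph{class} and $a$ the \emph{index} of the block. Set
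\begin{equation}
G^x=G_{1,x_1}\cup\dots\cup G_{m,x_m},\qquad x\in[k]^m .
\end{equation}
Each $G^x$ is distributed as $G$. Write $d$ for Hamming distance divided by length. Thus $G^x$ and $G^y$ differ in about a fraction $d(x,y)$ of their clauses, and $1-d(\sigma,\tau)$ is the overlap of two configurations.

\begin{definition}
An \emph{$(E,\gamma,\delta)$-family} is a collection $(\sigma^x)_{x\in[k]^m}$ in $\X^n$ such that
\[
H_{G^x}(\sigma^x)\ge E\ \text{ for all }x,\qquad\qquad d(\sigma^x,\sigma^y)\le\gamma\ \text{ whenever }d(x,y)\le\delta .
\]
The problem has an \emph{overlap gap at level $E$} if there is $\gamma>0$ with the following property. For every $\delta>0$ there are $m,k$ and $c>0$ such that, for all large $n$, an $(E,\gamma,\delta)$-family exists with probability at most $e^{-cn}$.
\end{definition}

In words, however one assigns solutions of energy $E$ to the grid, two almost identical instances receive macroscopically different solutions. The definition refers only to the existence of configurations, not to any algorithm. Our main result is the following dichotomy.

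\begin{theorem}\label{thm:main}
For every $\X$, $K$, $\alpha$ and every clause distribution:
\begin{itemize}
\item[$(i)$] If $E<\ALG$, a local algorithm with complexity $O(n)$ outputs $\sigma$ with $H_G(\sigma)\ge E$ with high probability, and there is no overlap gap at level $E$.
\item[$(ii)$] If $E>\ALG$, there is an overlap gap at level $E$. Any $\gamma>0$ with $(K\alpha+1)\sqrt{10\gamma}<E-\ALG$ will do.
\end{itemize}
In particular, $\ALG=\OPT$ if and only if there is no overlap gap at any level below $\OPT$.
\end{theorem}

Part $(i)$ is routine. The content is part $(ii)$, which turns the existence of finitely many solutions into a linear-time algorithm. It also shows that the overlap gap method is complete: it certifies every failure of local algorithms, up to the exact threshold.

One consequence concerns algorithms of unlimited computational power. Let $G_p$ be obtained from $G$ by deleting each clause with probability $p$ and adding ${\rm Poisson}(p\alpha n)$ new clauses. Call an algorithm $\mathcal A$ with seed $\omega$ \emph{stable} if for every $\gamma>0$ there is $\delta>0$ such that $\P\{d(\mathcal A(G,\omega),\mathcal A(G_p,\omega))>\gamma\}\to0$ for each $p\le\delta$.

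\begin{corollary}\label{coro:stable}
If $\mathcal A$ is stable and $E>\ALG$, then $\P\{H_G(\mathcal A(G,\omega))\ge E\}\to0$.
\end{corollary}

\begin{remark}[Scope]
The theorem identifies two thresholds but does not evaluate them. The constant in $O(n)$ is not made explicit. No hardness is claimed for unstable algorithms, such as Gaussian elimination. Our instances are arranged on a grid, and we do not know whether the ultrametric trees of \cite{HS} would suffice.
\end{remark}

Beyond Theorem \ref{thm:main}, we prove a fixed-degree counterpart of the theorem of \cite{Mon}. For $K=2$, the energy of any continuous replica symmetry breaking solution of the cavity equations, with extremal pure states, is attained by local algorithms. For models such as MAX-2-SAT, the existence of such solutions at low temperature implies $\ALG=\OPT$. We do not prove their existence.

Section \ref{sec:factor} establishes a general factorization theorem for grids of solutions. Section \ref{sec:proof} uses it to prove Theorem \ref{thm:main}. Section \ref{sec:rsb}, which is independent of the previous two, treats the cavity equations.

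\subsection{Further background}

Gamarnik and Sudan \cite{GS} introduced overlap gaps as an obstruction to local algorithms. Multi-overlap and ensemble versions followed \cite{RV,CGPR,Wein,BH}. They are sharp for independent sets as the degree diverges \cite{RV,Wein}, and within a constant factor for $K$-SAT as $K\to\infty$ \cite{BH}.

Exact agreement is known for mean field spin glasses. The branching overlap gap of Huang and Sellke \cite{HS} matches the algorithms of \cite{Sub,Mon,EMS1}, because both sides are given by a Parisi-type formula. These bounds transfer to sparse problems only as the density diverges \cite{EMS2,JMSS}. The problem at fixed degree is left open in \cite{EMS2}. Constant-degree polynomials have been compared directly with message passing in \cite{MW,EG}. Such reductions start from a function of the instance, whereas a family gives only boundedly many configurations, each of which may depend arbitrarily on all the blocks.

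Our proof combines Ramsey's theorem, a first moment bound related to the entropy inequalities of \cite{Bow,BS}, and conditional independence arguments modeled on the Aldous--Hoover theorem \cite{Kal}. Section \ref{sec:rsb} builds on the cavity method \cite{MP}, its continuous version \cite{Par,Con}, and the incremental updates of \cite{Mon,EMS2}.

\subsection{Notations}

We view instances as factor graphs. The \emph{empirical law} of a finite decorated factor graph is its law when rooted at a uniform variable $o$. We use the topology of local weak convergence. Limits of empirical laws are unimodular, so we may re-root them by the mass transport principle \cite{AL}. The empirical law of $G$ converges to that of the \emph{Poisson tree}, in which each variable belongs to ${\rm Poisson}(K\alpha)$ clauses. Deviations from this limit, and from the mean number of clauses, are exponentially unlikely by bounded differences.

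A \emph{factor of i.i.d.} is a measurable function of the tree and of i.i.d.\ seeds that commutes with isomorphisms. Finite-valued factors can be approximated in probability by local rules. Hence $\ALG$ is the supremum of $K^{-1}\E\sum_{c\ni o}J_c(\sigma_{\partial c})$ over factors of i.i.d.\ on the Poisson tree. We write $I(\cdot\,;\cdot)$ for mutual information and $\perp$ for independence.

\section{A general factorization theorem}\label{sec:factor}

Take blocks $G_{j,a}$, $a\in I_j$, for finite sets $I_1,\dots,I_m$. Form their union, in which each clause remembers its block. A \emph{labelling} gives each variable $v$ a label $\sigma_v^x\in\X$ for every $x\in\prod_jI_j$. A law on rooted labelled graphs is \emph{attainable} if each of its neighborhoods $U$ satisfies
\begin{equation}\label{eq:attain}
\limsup_{n\to\infty}\frac1n\log\P\{\text{some labelling has empirical law in }U\}=0 .
\end{equation}
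Without its labels, an attainable law is a Poisson tree with i.i.d.\ block names on the clauses.

A \emph{homogeneous grid} is a random rooted tree $\T$, with blocks $(j,a)\in[m]\times\Q$ and labels indexed by $\Q^m$, that has the following property. For finite $I_1,\dots,I_m\subset\Q$, keep only the corresponding blocks and labels, and take the component of the root. The result has an attainable law, and this law is unchanged when the sets $I_j$ are moved by increasing maps.

Fix $\eta\in(0,1)$. Give each clause an independent uniform mark in $[0,1]$, and delete the clauses with mark above $1-\eta$. In this section $\T$ denotes the thinned tree. The marks remove all automorphisms. The blocks with index $0$ will play the role of the actual instance. Let $z(x)=\{j:x_j=0\}$ and define:
\begin{itemize}
\item $T$, the component of the root in the blocks $(j,0)$, $j\in[m]$, without labels. It is a Poisson tree of density $(1-\eta)\alpha$ with i.i.d.\ classes and marks.
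\item $Z_S(v)$, for $S\subseteq[m]$, the component of $v$ in $\T$ after the blocks $(j,0)$, $j\notin S$, are removed. It is rooted at $v$ and carries the labels with $z(x)\subseteq S$.
\end{itemize}

\begin{proposition}\label{prop:factor}
If $\alpha K(K-1)D<m$, then $(Z_S(v))_{v\in T,\,|S|\le D}$ is distributed as a factor of i.i.d.\ on $T$.
\end{proposition}

For the next two lemmas, root $\T$ at a typical clause $c$ of a block $(i,0)$ and fix a position in $c$. The \emph{near side} consists of $c$ and the branch attached at that position. The \emph{far side} consists of the other $K-1$ branches. An \emph{observable} is a finite-valued function that reads a bounded neighborhood of $c$, finitely many blocks, finitely many label indices $x$, and finitely many binary digits of the marks.

\begin{lemma}\label{lem:cut}
Let $\xi$ and $\zeta$ be observables of the far and near sides. Suppose that at most $\ell$ of the indices $x$ that they read have $x_i=0$. Then
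\[
I(\xi;\zeta)\le C_0\,\ell,\qquad C_0=m\log|\X|/(\eta\alpha).
\]
\end{lemma}

\begin{proof}
The mark of $c$ is independent of everything else, so we may assume that $\zeta$ does not read it. Let $b$ be the total number of indices $x$ that are read. Choose $q$ rationals $a_1,\dots,a_q$, closer to $0$ than any nonzero index in use. Define $(\xi^s,\zeta^s)$ from $(\xi,\zeta)$ by renaming index $0$ of class $i$ as $a_s$. Together these observables read at most $b+q\ell$ indices $x$.

Consider the finite model with all the blocks involved. For each deleted clause of block $(i,a_s)$, evaluate $(\xi^s,\zeta^s)$ on this clause and the branches of retained clauses attached to it. Let $\hat p_s$ be the empirical distribution of the results. The marks are independent of the labelled graph. Hence, by homogeneity, \eqref{eq:attain} and the law of large numbers, the following holds for each $\eps>0$, along a subsequence, with probability $e^{-o(n)}$. Each of the $q$ blocks has at least $(1-\eps)\eta\alpha n/m$ deleted clauses, and some labelling puts every $\hat p_s$ within $\eps$ of the law of $(\xi,\zeta)$.

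Now fix the retained clauses, the numbers of deleted clauses, and the $b+q\ell$ configurations. The deleted clauses are i.i.d. For each of them $\xi^s$ and $\zeta^s$ are independent, since they are read at independent uniform variables. The relative entropy of $\hat p_s$ with respect to any product law is at least the mutual information under $\hat p_s$. By the method of types, the event above has probability at most
\[
\exp\{-q\,(\eta\alpha n/m)\,[I(\xi;\zeta)-o_\eps(1)]+o(n)\}
\]
for this labelling. A union bound over $|\X|^{(b+q\ell)n}$ labellings gives $I(\xi;\zeta)\le C_0(\ell+b/q)$. Let $q\to\infty$.
\end{proof}

The bound grows with the number of labels. The next lemma plays it against a larger number of copies of an observable, and obtains exact conditional independence.

\begin{lemma}\label{lem:decouple}
Let $S\subseteq[m]\setminus\{i\}$. Let $F$ and $N$ be the far and near sides, with the labels satisfying $z(x)\supsetneq S$ erased. For $j\in S$, let $W^j$ be the part of $F$ that can be reached from $c$ without using block $(j,0)$, with only the labels satisfying $x_j\ne0$. Set $W=(W^j)_{j\in S}$. Then
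\[
F\perp N\mid W .
\]
\end{lemma}

\begin{proof}
If $S=\emptyset$, no remaining label has $x_i=0$, and Lemma \ref{lem:cut} applies with $\ell=0$.

Otherwise let $\xi,\zeta,w$ be observables of $F,N,W$ respectively, reading $b$ indices $x$ in all. Put $\bar\xi=(\xi,w)$. Let $A$ be a set of $r$ rationals closer to $0$ than any nonzero index in use. For $y\in A^S$, define $(\bar\xi_y,\zeta_y)$ by renaming index $0$ of class $j$ as $y_j$, for each $j\in S$.

A remaining label with $x_i=0$ has $x_j\neq0$ for some $j\in S$. It therefore has at most $r^{|S|-1}$ distinct renamed copies. Order $A^S$ in any way. The chain rule and Lemma \ref{lem:cut} give
\[
\sum_{y\in A^S}I\big(\bar\xi_y;\zeta_y\,\big|\,(\bar\xi_{y'})_{y'<y}\big)\le I\big((\bar\xi_y)_y;(\zeta_y)_y\big)\le C_0\,b\,r^{|S|-1}.
\]
The sum has $r^{|S|}$ terms, so the term of some $y$ is at most $C_0b/r$.

In each class $j\in S$, apply an increasing bijection of $\Q$ that sends $y_j$ to $0$ and fixes the nonzero indices originally in use. This preserves the law and turns $(\bar\xi_y,\zeta_y)$ into $(\bar\xi,\zeta)$. If $y'\ne y$, then $y'_j\neq y_j$ for some $j$. The image of $\bar\xi_{y'}$ then avoids index $0$ of class $j$, so it is a function of $W^j$. We have found a function $w_r$ of $W$ such that
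\[
I(\xi;\zeta\mid w,w_r)\le I(\bar\xi;\zeta\mid w_r)\le C_0b/r .
\]
Keep $\xi,\zeta$ fixed, let $w$ increase to generate $W$, and take $r\gg b$ at each step. The conditional entropies of $\xi$, $\zeta$ and $(\xi,\zeta)$ given $(w,w_r)$ lie between those given $W$ and those given $w$. They therefore converge to the former. Thus $I(\xi;\zeta\mid W)=0$ for all observables.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:factor}]
An \emph{$S$-cluster} is a component of $T$ formed with the classes in $S$ only. For $|S|\le D$ it is almost surely finite, because its mean offspring number is at most $\alpha K(K-1)D/m<1$. The value of $Z_S$ at one variable of an $S$-cluster determines it on the whole cluster.

List the sets of size at most $D$ in order of nondecreasing size. Fix $S$, and let $\mathcal E$ be generated by $T$ and by the fields $Z_{S'}$ on $T$ for all earlier $S'$. We claim that, given $\mathcal E$, the restrictions of $Z_S$ to distinct $S$-clusters are independent. This suffices: the fields can then be generated in order, each cluster sampling from its conditional law with its own seeds.

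Let $C$ be the $S$-cluster of the root. Its \emph{boundary clauses} are the finitely many clauses of $T$ that touch $C$ and have class outside $S$. Let $\mathcal W$ be generated by $C$, its boundary clauses, and
\[
Z_{[m]\setminus\{j\}}(v),\qquad v\in C,\ j\in S .
\]
For a boundary clause $c$, take the side of $C$ as the near side, and define $F_c,N_c,W_c$ as in Lemma \ref{lem:decouple}. Re-root at $c$. The choice of the original root within $C$ involves only the near side, so the lemma gives $F_c\perp N_c\mid W_c$.

Now $W_c$ is $\mathcal W$-measurable. Also $\mathcal W$, $Z_S(o)$ and all $F_{c'}$ with $c'\ne c$ are functions of $(N_c,W_c)$. We can therefore drop the $F_c$ from the conditioning one at a time:
\begin{equation}\label{eq:peel}
{\rm Law}\big(Z_S(o)\mid\mathcal W,(F_c)_c\big)={\rm Law}\big(Z_S(o)\mid\mathcal W\big).
\end{equation}

The conditioning on the left determines $T$. It determines $Z_S$ outside $C$, because those components do not cross a boundary clause. It also determines every earlier $Z_{S'}(v)$, $v\in T$. Indeed $S'\not\supseteq S$, so this component either lies inside some $F_c$, or meets $C$ and can be read from $\mathcal W$. It remains to show that the right side of \eqref{eq:peel} is $\mathcal E$-measurable. This is clear if $S=\emptyset$.

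For $S\neq\emptyset$, let $\mathcal L\subseteq\mathcal W\cap\mathcal E$ be generated by $C$ and $Z_{S\setminus\{j\}}(v)$, $v\in C$, $j\in S$. Let $\xi$ be a bounded function of $Z_S(o)$ that uses finitely many indices. It uses index $0$ in no class outside $S$. In each such class, apply an increasing bijection $\Q\to\Q\setminus\{0\}$ that fixes the indices used by $\xi$.

This map fixes $\xi$ and $C$. It sends the data generating $\mathcal W$ to the data generating $\mathcal L$. (The boundary clauses are already part of $Z_{[m]\setminus\{j\}}$.) By homogeneity, $\E(\xi|\mathcal W)$ and $\E(\xi|\mathcal L)$ have the same $L^2$ norm. As $\mathcal L\subseteq\mathcal W$, they are equal.

Thus the law of $Z_S$ on $C$, given $\mathcal E$ and $Z_S$ on all other clusters, is $\mathcal E$-measurable. By unimodularity this holds for every cluster, which proves the claim.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

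Fix $E,\gamma,\delta>0$. Set $D=\lceil2/\delta\rceil$, and choose $m$ so large that
\begin{equation}\label{eq:m}
\alpha K(K-1)D<m,\qquad\P\{{\rm Bin}(m,\delta/2)>\delta m\}\le\gamma .
\end{equation}

\subsection{Extracting a homogeneous grid}

\begin{lemma}\label{lem:extract}
Suppose that, for every $k$, $\limsup_n n^{-1}\log\P\{\text{an }(E,\gamma,\delta)\text{-family exists}\}=0$. Then there is a homogeneous grid such that, before thinning,
\begin{equation}\label{eq:limit}
\frac1K\,\E\sum_{c\ni o,\ c\in G^x}J_c(\sigma^x_{\partial c})\ge E\quad\text{for all }x,\qquad\P(\sigma_o^x\ne\sigma_o^y)\le\gamma\quad\text{if }d(x,y)\le\delta .
\end{equation}
\end{lemma}

\begin{proof}
Consider the laws with index set $[k]^m$ whose unlabelled part is the Poisson tree and which satisfy \eqref{eq:limit}. They form a compact set, since the labels are finite-valued. Let $\Lambda_k$ be the closed subset of attainable laws.

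Outside an event of exponentially small probability, the empirical law of any family lies in a prescribed neighborhood of that compact set. Here the energy constraint passes to the limit because convergence of the number of clauses makes the degrees uniformly integrable. If $\Lambda_k$ were empty, a finite cover by neighborhoods violating \eqref{eq:attain} would contradict the hypothesis. So $\Lambda_k\ne\emptyset$.

Restriction to a sub-box $I_1\times\dots\times I_m$ of side $k'$, re-indexed increasingly, maps $\Lambda_k$ continuously into $\Lambda_{k'}$. Fix $L$. For each $k'\le L$, partition $\Lambda_{k'}$ into finitely many cells of diameter at most $1/L$. Take $k$ large and $\lambda\in\Lambda_k$, and color each sub-box of side $k'$ by the cell containing the restriction of $\lambda$.

By the product Ramsey theorem \cite{GRS}, some box of side $L$ is monochromatic for each $k'\le L$. Let $L\to\infty$ along a diagonal subsequence. We obtain laws $\lambda_{k'}\in\Lambda_{k'}$ such that every restriction of $\lambda_k$ to a sub-box of side $k'$ equals $\lambda_{k'}$. Their projective limit over finite subsets of $\Q$ is the required grid.
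\end{proof}

\subsection{Rounding and putting everything together}

We show next that one solution can almost be read from the fields of Proposition \ref{prop:factor}. We use the same grid, thinned with any $\eta$.

\begin{lemma}\label{lem:round}
There is a function $\hat\sigma_o$ of $(Z_S(o))_{|S|\le D}$ such that $\P(\hat\sigma_o\ne\sigma_o^{\bf0})\le10\gamma$.
\end{lemma}

\begin{proof}
Let $A\subset\Q$ have $r$ elements. For $x\in A^m$, let $f(x)\in\mathbb R^\X$ be the basis vector indexed by $\sigma_o^x$. Write $f=\sum_Sf_S$ for the Efron--Stein decomposition under the uniform measure on $A^m$. Obtain $y$ from a uniform $x$ by resampling each coordinate with probability $\delta/2$. By \eqref{eq:m} and \eqref{eq:limit},
\[
2\sum_S\big[1-(1-\delta/2)^{|S|}\big]\,\E|f_S(x)|^2=\E|f(x)-f(y)|^2\le4\gamma .
\]
The bracket exceeds $1/2$ when $|S|>D$. Hence $f^{\le D}=\sum_{|S|\le D}f_S$ satisfies $\E|f(x)-f^{\le D}(x)|^2\le4\gamma$.

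Now $f^{\le D}(x)$ is a linear combination of the averages of $f$ over $\{y:y_S=x_S\}$, $|S|\le D$, with coefficients depending only on $m$ and $D$. Restrict each average to those $y$ with $y_j\neq x_j$ for all $j\notin S$, and call the result $\tilde f(x)$. It differs from $f^{\le D}(x)$ by $O_m(1/r)$. For large $r$, some fixed $x$ thus has $\E|f(x)-\tilde f(x)|^2\le5\gamma$.

Translating the indices of each class, we may take $x={\bf0}$. The average belonging to $S$ then reads only labels with $z(y)=S$, so it is a function of $Z_S(o)$. Round $\tilde f({\bf0})$ to the nearest basis vector. An error requires $|f-\tilde f|^2\ge1/2$, and Markov's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with $(ii)$. Suppose that, for some $\delta$ and the $m$ of \eqref{eq:m}, no $k$ gives an exponential bound. Then Lemma \ref{lem:extract} applies. By Proposition \ref{prop:factor} and Lemma \ref{lem:round}, $\hat\sigma$ is a factor of i.i.d.\ on $T$.

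An algorithm can produce $T$ from the Poisson tree of density $\alpha$, by drawing classes and marks and ignoring the deleted clauses. On the retained clauses, $\sigma^{\bf0}$ has energy at least $(1-\eta)E$. By mass transport and Cauchy--Schwarz, replacing it with $\hat\sigma$ loses at most
\[
\E\big[\deg(o)\,{\bf1}\{\hat\sigma_o\ne\sigma_o^{\bf0}\}\big]\le(K\alpha+1)\sqrt{10\gamma}.
\]
The deleted clauses contribute a nonnegative amount. Letting $\eta\to0$ gives $\ALG\ge E-(K\alpha+1)\sqrt{10\gamma}$, which contradicts the choice of $\gamma$.

For $(i)$, take a local algorithm with limiting energy above $E$. We may assume that it reads finitely many bits of each seed, and returns a default value when the neighborhood is too large. It is then a finite table and runs in time $O(n)$.

Run it on all the $G^x$ with common seeds. The outputs $\sigma_v^x$ and $\sigma_v^y$ agree unless the relevant neighborhood of $v$ in $G^x\cup G^y$ contains a clause that is not shared. The fraction of such $v$ converges to a limit at most $C\,d(x,y)$, with $C$ independent of $m$ and $k$. So for $\delta<\gamma/C$ and any $m,k$, an $(E,\gamma,\delta)$-family exists with high probability.
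\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:stable}]
Take $\gamma$ from Theorem \ref{thm:main}$(ii)$, then $\delta$ from stability, and then $m,k$. Suppose that $\mathcal A$ reaches energy $E$ with probability at least $p_0>0$ along a subsequence. Apply Jensen's inequality once in each class and once in $\omega$. This shows that $\mathcal A$ succeeds on all the $G^x$, with a common seed, with probability at least $p_0^{k^m}$. By stability, its outputs then form a family with probability at least $p_0^{k^m}-o(1)$, a contradiction.
\end{proof}

\section{Relation with replica symmetry breaking}\label{sec:rsb}

In this section $K=2$. The clauses are the edges of a Poisson tree $T$ of mean degree $2\alpha$, and they carry i.i.d.\ marks. Set $\psi_{uv}=e^{\beta J_{uv}}$. For probability vectors $h_{u\to v}$ on $\X$, define
\[
Z_{uv}=\sum_{a,b}h_{u\to v}(a)\psi_{uv}(a,b)h_{v\to u}(b),\qquad Z_v=\sum_b\prod_{w\sim v}\sum_ah_{w\to v}(a)\psi_{wv}(a,b).
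\]
Define $Z_{v\to u}$ like $Z_v$, omitting $w=u$. The belief propagation equation
\begin{equation}\label{eq:BP}
h_{v\to u}(b)=\frac1{Z_{v\to u}}\prod_{w\sim v,\,w\ne u}\ \sum_ah_{w\to v}(a)\psi_{wv}(a,b)
\end{equation}
implies $Z_v=Z_{v\to u}Z_{uv}$.

\subsection{The cavity equations}

Let $\sW$ be the law of a Brownian motion on $[0,1]$ with countably many coordinates. Let $\mu:[0,1]\to[0,1]$ be nondecreasing. For a bounded functional $F$ of finitely many independent such motions $B$, let $\Phi$ be the bounded solution of
\begin{equation}\label{eq:BSDE}
\de\Phi_t=U_t\cdot\de B_t-\tfrac12\mu(t)|U_t|^2\de t,\qquad\Phi_1=F .
\end{equation}
This equation replaces the Parisi PDE; see \cite{Con} and Appendix \ref{app:bsde}. Let $\sQ(F)$ be the law with density $\exp\int_0^1\mu\,\de\Phi$ with respect to Wiener measure. The density is bounded away from $0$ and $\infty$, and under $\sQ(F)$ the path $B$ has drift $\mu U$.

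\begin{definition}
A \emph{continuous solution} of the cavity equations consists of $\mu$ and, for each directed edge $v\to u$, the following two objects. Both depend measurably on the component of $v$ in $T\setminus\{uv\}$.
\begin{itemize}
\item A map that expresses $h_{v\to u}$ as a function of a path $B_{v\to u}$.
\item A kernel that generates $B_{v\to u}$ from $(B_{w\to v})_{w\ne u}$. It is causal: the law of the output up to time $t$ depends only on the inputs up to time $t$.
\end{itemize}
We require that, when the inputs have law $\sQ(\log Z_{v\to u})$, the output is a Brownian motion in the joint filtration and \eqref{eq:BP} holds almost surely.
\end{definition}

With finitely many time steps, the last requirement says that the reweighted recursion reproduces the nested distributions of the cavity field. This is the usual replica symmetry breaking equation \cite{MP}. Continuity enters through the assumption that the hierarchy is generated by Brownian motion.

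Let $\nu_{uv}=\sQ(\log Z_{uv})$. Let $\nu_v$ be the joint law of the paths entering and leaving $v$, when the former have law $\sQ(\log Z_v)$ and the latter are drawn independently from the kernels. Write $\Phi^v,\Phi^{v\to u},\Phi^{uv}$ for the solutions of \eqref{eq:BSDE} with terminal values $\log Z_v,\log Z_{v\to u},\log Z_{uv}$.

\begin{lemma}\label{lem:consistent}
Under $\nu_v$, the pair $(B_{u\to v},B_{v\to u})$ has law $\nu_{uv}$. The processes $\Phi^v$ and $\Phi^{uv}$ have the same integrand $U_{u\to v}$ against $B_{u\to v}$.
\end{lemma}

\begin{proof}
Let $\P_0$ be the law with independent Wiener inputs at $v$ and with $B_{v\to u}$ drawn from its kernel. By causality, the inputs are Brownian in the joint filtration. Let $\P_1$ be $\P_0$ tilted by $\exp\int\mu\,\de\Phi^{v\to u}$. Under $\P_1$, the paths $B_{u\to v}$ and $B_{v\to u}$ are independent Brownian motions in this filtration. Hence $\Phi^{uv}+\frac12\int\mu\,\de\langle\Phi^{uv}\rangle$ is a $\P_1$-martingale.

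By Girsanov's theorem, $\Psi=\Phi^{v\to u}+\Phi^{uv}$ makes $\Psi+\frac12\int\mu\,\de\langle\Psi\rangle$ a local $\P_0$-martingale. Since $\Psi_1=\log Z_v$, uniqueness gives $\Psi=\Phi^v$. Thus $\nu_v$ is $\P_1$ tilted by $\exp\int\mu\,\de\Phi^{uv}$, which proves the first claim. The second holds because $\Phi^{v\to u}$ and $B_{v\to u}$ have zero covariation with $B_{u\to v}$.
\end{proof}

The laws $\nu_v$ can therefore be glued along the edges into a Markov field $\nu$ of paths. The resulting messages solve \eqref{eq:BP}. They define a Markov chain $\pi$ of spins on $T$, the \emph{pure state}, with edge marginals $h_{u\to v}\psi_{uv}h_{v\to u}/Z_{uv}$. We call the solution \emph{extremal} if $\pi$ is almost surely tail trivial. Its energy is $\mathcal E_\beta=\alpha\,\E\,\pi(J_{uv})$.

A model is in the \emph{Panchenko--Talagrand class} if $\X=\{\pm1\}$ and $\psi(\sigma,\tau)=a(1+bf_1(\sigma)f_2(\tau))$. Here $f_1,f_2$ are i.i.d.\ and independent of $(a,b)$, $|bf_1f_2|<1$, and $\E(-b)^r\ge0$ for all $r\geq1$. MAXCUT, MAX-2-SAT and the $\pm J$ spin glass belong to it for every $\beta$.

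\begin{theorem}\label{thm:rsb}
Suppose that the cavity equations at inverse temperature $\beta$ have an extremal continuous solution. Then $\ALG\ge\mathcal E_\beta$. In the Panchenko--Talagrand class, also $\OPT\le\mathcal E_\beta+(\log2)/\beta$. In that class, the existence of such solutions for arbitrarily large $\beta$ thus implies $\ALG=\OPT$.
\end{theorem}

\subsection{A general message passing algorithm}

We shall run the cavity equations with a small delay. The errors this creates could grow from one round to the next. The following lemma repairs them on the edge where they occur.

Consider $R$ rounds of communication, with symbols in a standard probability space. A \emph{strategy} $p$ gives a positive conditional density for the symbol $a_k$ sent in round $k$, given the symbols $a_{<k}$ sent and $b_{<k}$ received earlier. Write $p(a_{\le k}\|b)$ for the product of the first $k$ densities.

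Suppose that each directed edge has a strategy $p_{u\to v}$. Suppose also that each vertex has a randomized rule for sending symbols, based on its past. The \emph{record} $V_v$ lists what $v$ sends and receives. Let $\tilde\nu_v$ be its law when every neighbor $w$ is replaced by $p_{w\to v}$, and assume that its edge marginals have positive densities. Let $\tilde\nu_{uv}$ be the law of the exchange between $p_{u\to v}$ and $p_{v\to u}$.

\begin{lemma}\label{lem:repair}
Suppose that the $uv$-marginals of $\tilde\nu_u$ and $\tilde\nu_v$ are within $\eps_{uv}$ of $\tilde\nu_{uv}$ in total variation. Then there are records $V_v\sim\tilde\nu_v$, forming a factor of i.i.d., such that:
\begin{itemize}
\item[$(a)$] $V_u$ and $V_v$ agree on the edge $uv$ with probability at least $1-7\sqrt{\eps_{uv}}$.
\item[$(b)$] Given its own entries for $uv$, the record $V_u$ is independent of all records on the side of $v$.
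\end{itemize}
\end{lemma}

\begin{proof}
Let $q_{u\to v}$ be the strategy that $u$ presents to $v$ when its other neighbors $w$ are replaced by $p_{w\to u}$. Let $a,b$ be the sequences submitted by $u,v$, and set $s=\sqrt{\eps_{uv}}$ and
\[
r_k=\frac{q_{u\to v}(a_{\le k}\|b)}{p_{u\to v}(a_{\le k}\|b)},\qquad r_k'=\frac{q_{v\to u}(b_{\le k}\|a)}{p_{v\to u}(b_{\le k}\|a)} .
\]
Let $\chi_k$ be the indicator that $(1-s)\max(r_j,r'_j)\le1$ for all $j\le k$.

The edge is initially alive with probability $1-s$, and it stays alive while $\chi_k=1$. A live edge delivers the submitted symbols. A dead edge delivers to $v$ a fresh symbol $\hat a_k$, with density proportional to
\begin{equation}\label{eq:residual}
p_{u\to v}(\hat a_{\le k}\|b)-(1-s)\,q_{u\to v}(\hat a_{\le k}\|b)\,\chi_k(\hat a,b)\ \ge0 ,
\end{equation}
where $\hat a_{<k}$ are the earlier delivered symbols. It treats $u$ symmetrically.

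We claim that each edge, together with the subtree behind it, responds exactly as $p_{u\to v}$. Assume this for $k-1$ rounds on all edges. Then $u$ responds as $q_{u\to v}$ for $k$ rounds. Fix the input $b$. The subtracted term in \eqref{eq:residual} is the density of delivering $\hat a_{\le k}$ and being alive in round $k$. By induction, the density of delivering $\hat a_{<k}$ and being dead in round $k$ is the integral of \eqref{eq:residual} over $\hat a_k$. So the live and dead parts add up to $p_{u\to v}(\hat a_{\le k}\|b)$. The response is causal, so the same holds for adaptively chosen $b$. This proves the claim, and hence $V_v\sim\tilde\nu_v$.

Property $(b)$ holds because the joint density factors into two terms, coupled only through the entries of $V_u$ for $uv$.

The edge survives all rounds with probability $(1-s)\,\tilde\nu_{uv}(r_Rr'_R\chi_R)$. Under $\tilde\nu_{uv}$, both $r_k$ and $r'_k$ are martingales of mean one, with terminal values within $2s^2$ of $1$ in $L^1$. By Doob's inequality, both stay in $[1-s,1+s]$ with probability at least $1-4s$. The survival probability is thus at least $(1-s)^3(1-4s)\ge1-7s$.
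\end{proof}

\subsection{Proof of Theorem \ref{thm:rsb}}

\emph{The algorithm.} Cut $[0,1]$ into $R$ equal intervals. The symbol of round $k$ is the increment of a path over the $k$-th interval. Let $\theta B$ be the path $B$ delayed by $1/R$, with a fresh Brownian initial segment. Vertex $v$ feeds the paths it receives to its kernels, and sends $\theta B_{v\to u}$. This is a valid rule by causality.

The map $\theta$ preserves $\sW$ and tends to the identity as $R\to\infty$. Approximation by continuous functions gives, for every bounded measurable $g$,
\begin{equation}\label{eq:shift}
g(B,\theta B')-g(B,B')\to0\quad\text{in }L^1(\sW\otimes\sW).
\end{equation}
Apply this to the density of $\nu_{uv}$. It follows that the edge marginals of $\nu_v^\theta$, the law $\nu_v$ with delayed outputs, tend to $\nu_{uv}$ in total variation.

By Lemma \ref{lem:consistent}, $B_{u\to v}$ has the same drift $\mu U_{u\to v}$ under $\nu_v$ and $\nu_{uv}$, and this drift depends only on the two paths on $uv$. Approximate it in $L^2(\nu_{uv}\otimes\de t)$ by a bounded predictable step process that is continuous in those paths. Take $R$ to refine its steps. Let $p_{u\to v}$ be the strategy that emits Brownian motion with this approximate drift.

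By Girsanov's theorem, the relative entropy of $\nu_{uv}$ with respect to $\tilde\nu_{uv}$ is half the squared $L^2$ error of the drifts. The same is true of $\nu_v^\theta$ with respect to $\tilde\nu_v$, with the approximate drifts evaluated at the delayed outputs. Let first $R\to\infty$ and then the approximation error tend to zero. Both entropies vanish, in probability over $T$. Hence Lemma \ref{lem:repair} applies with $\eps_{uv}\to0$.

\emph{Convergence to the cavity field.} Let $u$ have parent $v$ in a finite rooted subtree. Let $g$ be a product of bounded measurable functions of the pairs of paths on the other edges of $u$. Let $\bar g$ be its conditional expectation under $\nu_u$, given the pair on $uv$. Apply \eqref{eq:shift} to the factors of $g$ and to $\bar g$. This shows that the corresponding conditional expectation under $\nu_u^\theta$ converges to $\bar g$ in $L^1$, and so does the one under $\tilde\nu_u$.

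Using $(a)$ and $(b)$, we can thus integrate out the vertices one by one, starting from the leaves. The joint law of the messages on any finite subtree converges to their law under $\nu$.

By Lemma \ref{lem:sample} below, there is a factor of $T$, the messages and fresh seeds whose energy under $\nu$ is arbitrarily close to $\mathcal E_\beta$. We may approximate it by one that depends continuously on finitely many messages. Applying that factor to the messages just constructed gives $\ALG\ge\mathcal E_\beta$.

\emph{The upper bound.} In the Panchenko--Talagrand class, the interpolation bound of \cite{PT} (see also \cite[Theorem 3]{LO}) reads
\begin{equation}\label{eq:PT}
\limsup_n\frac1n\,\E\log\sum_\sigma e^{\beta nH_G(\sigma)}\le\E\Phi^o_0-\alpha\,\E\Phi_0^{uv}.
\end{equation}
It holds for arbitrary trial fields and any nondecreasing step function $\mu$ with values in $(0,1)$. It extends to our $\mu$ by continuity. By \eqref{eq:BSDE},
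\[
\Phi_0=\E_{\sQ(F)}F-\tfrac12\,\E_{\sQ(F)}\int_0^1\mu|U|^2\de t .
\]
By Lemma \ref{lem:consistent} and mass transport, the integral terms cancel in \eqref{eq:PT}. What remains is the Bethe free energy of the pure state:
\[
\E\log Z_o-\alpha\,\E\log Z_{uv}=\beta\mathcal E_\beta+\E\,{\rm Ent}_\pi(\sigma_o)-\alpha\,\E I_\pi(\sigma_u;\sigma_v)\le\beta\mathcal E_\beta+\log2 .
\]
The left side of \eqref{eq:PT} is at least $\beta\,\OPT$. \qed

\appendix

\section{The backward equation}\label{app:bsde}

We recall the standard facts used about \eqref{eq:BSDE}; compare \cite{Kob,Con}. In any filtration, let $\Phi$ be a bounded continuous semimartingale such that $M=\Phi+\frac12\int\mu\,\de\langle\Phi\rangle$ is a local martingale. It\^o's formula for $e^{2\Phi}$ bounds the BMO norm of $M$ in terms of $\|\Phi\|_\infty$.

Let $(\Phi',M',\mu')$ be a second such triple with the same terminal value. Tilt the measure by the stochastic exponential of $\frac12\int\mu\,\de(M+M')$. Then $\Phi-\Phi'+\frac12\int(\mu-\mu')\,\de\langle M'\rangle$ is a martingale. Such changes of measure preserve BMO \cite{Kaz}, so $\|\Phi-\Phi'\|_\infty\le C\|\mu-\mu'\|_\infty$. This gives uniqueness and continuity in $\mu$.

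On an interval $[s,t]$ where $\mu$ equals a constant $x$, the solution is $\Phi_s=x^{-1}\log\E[e^{x\Phi_t}|\mathcal F_s]$, read as $\E[\Phi_t|\mathcal F_s]$ when $x=0$. A monotone $\mu$ is a uniform limit of step functions, so existence follows, with $|\Phi|\le\|F\|_\infty$. Finally, $\int\mu\,\de\Phi$ is bounded by integration by parts.

\section{Rounding the messages}\label{app:round}

The rounding step inserts edges gradually, in the spirit of the sampler of \cite{Eft}.

\begin{lemma}\label{lem:sample}
Let $\pi$ be a tail trivial finite-state Markov chain on a locally finite tree. There are factors of the tree, the edge marginals of $\pi$ and i.i.d.\ seeds whose edge marginals converge to those of $\pi$.
\end{lemma}

\begin{proof}
Fix $L$ and $M$, and give the edges i.i.d.\ uniform times in $[M]$. Let $\pi_j$ be the Markov chain that keeps the edge marginals of $\pi$ on edges of time at most $j$, and replaces them by product laws elsewhere. Each vertex $v$ will hold a configuration $\tau^v$ on the whole tree, with law $\pi_j$ after stage $j$. Initially all vertices hold the same sample of $\pi_0$. They all use the same seeds.

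At stage $j$, consider an edge $e$ of time $j$. If another such edge lies within distance $2L+1$, reject $e$; each side then redraws the entire opposite side from $\pi_j$. Otherwise, let $\xi,\xi'$ be the spins at distance $L$ from $e$ on its two sides. Let $Q$ be their law under $\pi_j$. Their law under $\pi_{j-1}$ is the product $P$ of the marginals of $Q$.

Accept $e$ with probability $\min(1,Q/P)$, and redraw the spins enclosed by $\xi,\xi'$ from $\pi_j$. On rejection, the vertices on the side of $\xi$ redraw $\xi'$ with probability proportional to $(Q-P)_+(\xi,\cdot)$. They then redraw the enclosed spins, and all spins beyond $\xi'$, from $\pi_j$. The other side acts symmetrically.

Seen from either side, the resulting boundary has law $Q$, and the spins on the near boundary are unchanged. Exploring outward from $v$ and using the Markov property shows that $\tau^v\sim\pi_j$.

The update depends on $v$ only through the side of each rejected edge on which $v$ lies. So $\tau^u=\tau^v$ for neighbors $u,v$, unless $uv$ itself is rejected. As $M\to\infty$, the probability of that event is at most the total variation distance between the joint law of $(\xi,\xi')$ under $\pi$ and the product of its marginals. This distance vanishes as $L\to\infty$, by tail triviality. Vertex $v$ outputs $\tau_v^v$.
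\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AL} D. Aldous and R. Lyons, Processes on unimodular random networks, \emph{Electron. J. Probab.} (2007).
\bibitem{BS} \'A. Backhausz and B. Szegedy, On large-girth regular graphs and random processes on trees, \emph{Random Struct. Alg.} (2018).
\bibitem{Bow} L. Bowen, The ergodic theory of free group actions: entropy and the $f$-invariant, \emph{Groups Geom. Dyn.} (2010).
\bibitem{BH} G. Bresler and B. Huang, The algorithmic phase transition of random $k$-SAT for low degree polynomials, \emph{FOCS} (2021).
\bibitem{CGPR} W.-K. Chen, D. Gamarnik, D. Panchenko and M. Rahman, Suboptimality of local algorithms for a class of max-cut problems, \emph{Ann. Probab.} (2019).
\bibitem{Con} F. Concetti, The full replica symmetry breaking in the Ising spin glass on random regular graph, arXiv:1712.00367; see also arXiv:2508.17049.
\bibitem{Eft} C. Efthymiou, On sampling symmetric Gibbs distributions on sparse random graphs and hypergraphs, \emph{ICALP} (2022).
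\bibitem{EMS1} A. El Alaoui, A. Montanari and M. Sellke, Optimization of mean-field spin glasses, \emph{Ann. Probab.} (2021).
\bibitem{EMS2} A. El Alaoui, A. Montanari and M. Sellke, Local algorithms for maximum cut and minimum bisection on locally treelike regular graphs of large degree, \emph{Random Struct. Alg.} (2023).
\bibitem{EG} H. El Cheairi and D. Gamarnik, Algorithmic universality, low-degree polynomials, and max-cut in sparse random graphs, arXiv:2412.18014.
\bibitem{GS} D. Gamarnik and M. Sudan, Limits of local algorithms over sparse random graphs, \emph{Ann. Probab.} (2017).
\bibitem{GRS} R. Graham, B. Rothschild and J. Spencer, \emph{Ramsey Theory}, 2nd ed., Wiley (1990).
\bibitem{HS} B. Huang and M. Sellke, Tight Lipschitz hardness for optimizing mean field spin glasses, \emph{Comm. Pure Appl. Math.} (2025).
\bibitem{JMSS} C. Jones, K. Marwaha, J. S. Sandhu and J. Shi, Random Max-CSPs inherit algorithmic hardness from spin glasses, \emph{ITCS} (2023).
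\bibitem{Kal} O. Kallenberg, \emph{Probabilistic Symmetries and Invariance Principles}, Springer (2005).
\bibitem{Kaz} N. Kazamaki, \emph{Continuous Exponential Martingales and BMO}, Springer (1994).
\bibitem{Kob} M. Kobylanski, Backward stochastic differential equations and partial differential equations with quadratic growth, \emph{Ann. Probab.} (2000).
\bibitem{LO} M. Lelarge and M. Oulamara, Replica bounds by combinatorial interpolation for diluted spin systems, arXiv:1708.02457.
\bibitem{Lop} P. Lopatto, Full replica symmetry breaking in the Sherrington--Kirkpatrick model, arXiv:2607.11756.
\bibitem{MP} M. M\'ezard and G. Parisi, The Bethe lattice spin glass revisited, \emph{Eur. Phys. J. B} (2001).
\bibitem{Mon} A. Montanari, Optimization of the Sherrington--Kirkpatrick Hamiltonian, \emph{FOCS} (2019).
\bibitem{MW} A. Montanari and A. Wein, Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation, arXiv:2212.06996.
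\bibitem{PT} D. Panchenko and M. Talagrand, Bounds for diluted mean-fields spin glass models, \emph{Probab. Theory Relat. Fields} (2004).
\bibitem{Par} G. Parisi, The marginally stable Bethe lattice spin glass revisited, \emph{J. Stat. Phys.} (2017).
\bibitem{RV} M. Rahman and B. Vir\'ag, Local algorithms for independent sets are half-optimal, \emph{Ann. Probab.} (2017).
\bibitem{Sub} E. Subag, Following the ground states of full-RSB spherical spin glasses, \emph{Comm. Pure Appl. Math.} (2021).
\bibitem{Wein} A. Wein, Optimal low-degree hardness of maximum independent set, \emph{Math. Stat. Learn.} (2022).
\end{thebibliography}

\end{document}
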